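\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{lmodern}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Hk}{\mathsf{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Lk}{\mathrm{Lk}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{The approximation property is not preserved by amalgamated free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the approximation property (AP) of Haagerup and Kraus fails for an amalgam of two metabelian groups over an abelian subgroup, and for an amalgam of two free groups of rank two. In the other direction, every graph of hyperbolic groups with quasiconvex edge groups has the AP. One ingredient is an extension of the Hankel matrix criterion of Mei and de la Salle to functions of the distance from a quasiconvex set. The other is a telescoping argument that moves alternately in the two factors of an amalgam.
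\end{abstract}

\section{Introduction}

The Fej\'er kernels give finitely supported functions on $\Z$ that tend to $1$ and have norm one as Fourier multipliers. For a discrete group $G$, one looks in the same way for finitely supported functions tending to $1$ in the algebra $B_2(G)$ of completely bounded Fourier multipliers. If this can be done with a bounded net, $G$ is \emph{weakly amenable}. If it can be done in the weak* topology of $B_2(G)$, then $G$ has the \emph{approximation property} (AP) of Haagerup and Kraus \cite{HK94}. The AP lies between weak amenability and exactness. It is equivalent to the operator space approximation property (OAP) of $C^*_r(G)$, and to the weak* OAP of the von Neumann algebra $\mathcal L(G)$.

Much of the usefulness of the AP comes from its permanence properties. It passes to subgroups, increasing unions, extensions and free products (\cite{HK94}, \cite[\S 12.4]{BO08}; see \cite{DKV} for quantum groups). Does it pass to \emph{amalgamated} free products? For the two neighbouring properties the answer is known. Exactness does, by a theorem of Dykema \cite{D04}. Weak amenability does not, since $\Z^2\rtimes SL_2(\Z)$ is an amalgam of two amenable groups and is not weakly amenable (see \cite{O12}). That group is an extension of weakly amenable groups, so it has the AP. There are positive results for amalgams over finite subgroups \cite{BP93,RX06} and for certain relatively hyperbolic groups \cite{GRT}. To our knowledge the question for the AP has remained open, even for amenable factors.

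One difficulty is that exact groups without the AP are scarce. The first ones were found by Lafforgue and de la Salle \cite{LdlS11}. The examples known to us \cite{LdlS11,HdL13,LdlSW} all come from lattices in higher rank groups or buildings and contain infinite subgroups with property (T). Such a subgroup fixes a vertex whenever it acts on a tree, so these examples give no information on the question.

We answer the question in the negative, and we identify a large class of amalgams for which the answer is positive. The positive result builds on the work of Mei and de la Salle \cite{MdlS17}. Using a construction of Ozawa \cite{O08}, they showed that a radial multiplier on a hyperbolic graph is controlled by the successive differences of its symbol, arranged in the Hankel matrix
\[ \Hk_\phi=\big(\phi(j+k)-\phi(j+k+1)\big)_{j,k\geq 0}. \]
Our first ingredient is that one of the two points may be replaced by a quasiconvex set.

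\begin{thm}\label{thm:qc}
Let $\Gamma$ be a hyperbolic graph with bounded degree. Let $\mathcal C$ be a family of nonempty $\kappa$-quasiconvex sets of vertices, such that each vertex belongs to at most $m$ of them. There is a constant $M$ such that, for every finitely supported $\phi\colon\N\to\C$, the kernel
\[ (x,C)\in\Gamma\times\mathcal C\mapsto \phi(d(x,C)) \]
is a Schur multiplier of norm at most $M\|\Hk_\phi\|_{S^1}$.
\end{thm}

Radial multipliers on the Bass--Serre tree reduce the AP of an amalgam to a problem about words of a fixed length. Theorem \ref{thm:qc} then removes the letters one at a time.

\begin{thm}\label{thm:positive}
Let $G$ act on a tree. Assume that the vertex stabilizers are hyperbolic, and that the stabilizer of each edge is quasiconvex in the stabilizers of its endpoints. Then $G$ has the AP.
\end{thm}

No malnormality or flaring condition is imposed, so $G$ may be far from hyperbolic. For instance, the theorem covers all amalgams and HNN extensions of finitely generated free groups over finitely generated subgroups.

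For general amalgams the problem about words of length two already has a negative answer. This is our main result.

\begin{thm}\label{thm:main}
There are locally finite metabelian groups $G_0,G_1$ with a common abelian subgroup $H$ such that $G_0*_HG_1$ is finitely generated and does not have the AP.
\end{thm}

This group is exact, and all its subgroups with property (T) are finite. It shows that reduced amalgamated free products of AF algebras can fail the OAP. A second construction shows that quasiconvexity cannot be dropped from Theorem \ref{thm:positive}, even for free groups.

\begin{thm}\label{thm:free}
There is an amalgam $G=\mathbb F_2*_H\mathbb F_2$ of two free groups of rank two that does not have the AP. Moreover $L^p(\mathcal L(G))$ fails the OAP for every $p\in(1,\infty)\setminus\{2\}$.
\end{thm}

Successive differences also appear in the counterexamples. On a tree, the differences $\phi(n)-\phi(n+1)$ of a multiplier are summable, but their mass can be pushed arbitrarily far out at no cost in norm. This is what produces the approximations in Theorem \ref{thm:positive}. We construct averages on $G_0G_1$ whose differences are \emph{uniformly} summable over the unit ball of $B_2(G)$, so that the limit at infinity becomes weak* continuous. This form of obstruction, and the idea of alternating between two kinds of moves, are due to Lafforgue \cite{L08} and to Lafforgue and de la Salle \cite{LdlS11}. The estimate for Heisenberg groups that we use is of a standard type \cite{DJ02,EJ10}, and Oppenheim \cite{Op23} has chained such estimates inside $SL_3(\Z)$. What is new here is that all the moves of one kind fit into a single amenable, or free, group.

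Section \ref{sec:radial} collects the background and proves Theorems \ref{thm:qc} and \ref{thm:positive}. Theorem \ref{thm:main} is proved in Section \ref{sec:failure} and Theorem \ref{thm:free} in Section \ref{sec:free}. Section \ref{sec:oa} gives the consequences for operator algebras and some variants.

\medskip
\noindent{\bf Notation:} $\N=\{0,1,2,\dots\}$, and $S^p$ is the Schatten class. Finitely supported functions on a group are multiplied by convolution when they are regarded as measures. For a finite subgroup $K$ we write $e_K$ for the uniform probability measure on $K$. It is a projection in the group algebra.

\section{Radial multipliers and quasiconvex sets}\label{sec:radial}

\subsection{Background on Schur multipliers and the AP}

For a kernel $k\colon X\times Y\to\C$, let $\|k\|_m$ be the norm of entrywise multiplication by $k$ on $B(\ell^2(Y),\ell^2(X))$. By Grothendieck's theorem \cite[Theorem 5.1]{Pis01}, $\|k\|_m$ is the infimum of $\sup_x\|P(x)\|\sup_y\|Q(y)\|$ over all Hilbert space factorizations $k(x,y)=\langle P(x),Q(y)\rangle$. We use the following consequences freely. The norm is submultiplicative, and it does not increase when rows or columns are deleted or repeated. The norm of a block diagonal kernel is the supremum of the norms of its blocks. Finally,
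\begin{equation}\label{eq:row}
\sup_{x,y}|k(x,y)|\leq\|k\|_m\leq\sup_x\sum_y|k(x,y)|.
\end{equation}

The space $B_2(G)$ consists of the functions $\varphi$ on $G$ for which $\|\varphi\|_{B_2}=\|(\varphi(x^{-1}y))_{x,y\in G}\|_m$ is finite. It is the dual of the completion $Q(G)$ of $\ell^1(G)$ for the norm
\[ \|\mu\|_Q=\sup\{|\langle\mu,\varphi\rangle| : \|\varphi\|_{B_2}\leq1\},\qquad \langle\mu,\varphi\rangle=\sum_g\mu(g)\varphi(g); \]
see \cite{HK94}. On bounded sets, weak* convergence is pointwise convergence. Left and right translations are isometries of $Q(G)$, and pointwise multiplication in $B_2(G)$ is separately weak* continuous.

Let $\I(G)$ be the weak* closure of the finitely supported functions. It is a translation invariant ideal of $B_2(G)$, and $G$ has the AP if and only if $1\in\I(G)$. For a subgroup $K$, extension by zero is a weak* continuous isometry $B_2(K)\to B_2(G)$. Hence if $K$ has the AP, the indicator function of every coset of $K$ belongs to $\I(G)$.

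We need three facts about radial multipliers. The first is from \cite{HSS10} (see also \cite[\S 2.2]{MdlS17}). The other two are contained in \cite[Theorems 1.2 and 3.1]{MdlS17}.

\begin{thm}\label{thm:known}
Let $\phi\colon\N\to\C$ be finitely supported.
\begin{enumerate}
\item[(i)] On every tree, $\|(\phi(d(x,y)))\|_m\leq2\|\Hk_\phi\|_{S^1}$.
\item[(ii)] On a hyperbolic graph $\Gamma$ with bounded degree, $\|(\phi(d(x,y)))\|_m\leq M_\Gamma\|\Hk_\phi\|_{S^1}$, where $M_\Gamma$ depends only on $\Gamma$.
\item[(iii)] If $f\colon[0,\infty)\to\R$ is of class $C^2$ with compact support, and $\phi_N(n)=f(n/N)$, then $\sup_{N\geq1}\|\Hk_{\phi_N}\|_{S^1}<\infty$.
\end{enumerate}
\end{thm}

From now on we fix such an $f$ with $f(0)=1$, so that $\phi_N\to1$ pointwise.

\subsection{The distance to a quasiconvex set}

Let the geodesic triangles of $\Gamma$ be $\delta$-thin. A set $C$ is \emph{$\kappa$-quasiconvex} if every geodesic joining two of its points stays within distance $\kappa$ of $C$. We use the standard projection inequality \cite[Chapter 10, \S 2]{CDP90}: there is an integer $R=R(\delta,\kappa)\geq1$ such that, if $p,q$ are points of $C$ nearest to $x,y$ respectively and $d(p,q)>R$, then
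\begin{equation}\label{eq:proj}
d(x,y)\geq d(x,p)+d(p,q)+d(q,y)-R .
\end{equation}

Fix a vertex $o$. For each $C\in\mathcal C$ choose a point $c\in C$ nearest to $o$, and let $C^\flat$ be the set of points of $C$ within distance $R$ of $c$. For each vertex $x$ choose a geodesic $x=x_0,x_1,\dots$ from $x$ to $o$, and put $x_j=o$ for $j\geq d(x,o)$.

\begin{lemma}\label{lem:fellow}
If $d(x,C)\leq j<d(x,C^\flat)$, then $d(x_j,C)\leq L:=R+\kappa+4\delta$.
\end{lemma}

\begin{proof}
Let $p\in C$ be nearest to $x$. Since $d(x,C)<d(x,C^\flat)$, we have $d(p,c)>R$. The point $x_j$ is within $2\delta$ of a point $w\in[x,p]\cup[p,c]\cup[c,o]$. If $x_j=o$ we take $w=o$, regarded as a point of $[c,o]$.

If $w\in[c,o]$, then $c$ is a point of $C$ nearest to $w$. By \eqref{eq:proj} and the inequality $d(x,c)>j$,
\[ j+2\delta\geq d(x,w)\geq d(x,c)+d(c,w)-R>j+d(c,w)-R, \]
so $d(w,C)\leq R+2\delta$. If $w\in[p,c]$, then $d(w,C)\leq\kappa$. In the remaining case $w\in[x,p]$ and $d(x,x_j)=j$. Then $d(x,w)\geq j-2\delta\geq d(x,p)-2\delta$, so $d(w,p)\leq2\delta$.
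\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qc}]
Put $h(n)=\phi(n)-\phi(n+1)$. The diagonal and the first superdiagonal of $\Hk_\phi$ show that $\|h\|_{\ell^1}\leq2\|\Hk_\phi\|_{S^1}$. Its first row shows that $\|h\|_{\ell^2}\leq\|\Hk_\phi\|_{S^1}$.

We first treat the kernel $\phi(d(x,C^\flat))$. For each $C$, add to $\Gamma$ a vertex $v_C$, joined to each point of $C^\flat$ by a new path of length $R$. Call the resulting graph $\Gamma'$. It has bounded degree. As $C^\flat$ has diameter at most $2R$, the inclusion $\Gamma\subset\Gamma'$ is isometric. Every vertex of $\Gamma'$ is within $R$ of $\Gamma$, so $\Gamma'$ is hyperbolic. Moreover $d(x,v_C)=R+d(x,C^\flat)$ for $x\in\Gamma$. Hence
\[ \phi(d(x,C^\flat))=\tilde\phi(d(x,v_C)),\qquad \tilde\phi(n)=\phi(\max(n-R,0)). \]
The matrix $\Hk_{\tilde\phi}$ is obtained from $\Hk_\phi$ by adding $R$ rows, each of norm $\|h\|_{\ell^2}$. By Theorem \ref{thm:known}(ii), our kernel has norm at most $M_{\Gamma'}(R+1)\|\Hk_\phi\|_{S^1}$.

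The remainder is a telescoping sum:
\[ \phi(d(x,C))-\phi(d(x,C^\flat))=\sum_{d(x,C)\leq j<d(x,C^\flat)}h(j). \]
Let $b$ bound the cardinality of the balls of radius $L$. By Lemma \ref{lem:fellow}, for fixed $x$ and $j$ the term $h(j)$ occurs for at most $mb$ sets $C$. Each row of the remainder therefore has $\ell^1$-norm at most $mb\|h\|_{\ell^1}$, and \eqref{eq:row} finishes the proof.
\end{proof}

Say that a subgroup $H$ of a group $K$ \emph{admits cut-offs} if there is a net of finitely supported functions $\psi_\alpha$ on $K/H$, tending to $1$ pointwise, such that the kernels $(x,u)\in K\times K/H\mapsto\psi_\alpha(x^{-1}u)$ are uniformly bounded Schur multipliers. For $H=\{e\}$ this is the weak amenability of $K$.

\begin{corollary}\label{cor:cutoff}
Every quasiconvex subgroup $H$ of a hyperbolic group $K$ admits cut-offs.
\end{corollary}

\begin{proof}
The cosets $gH$ are disjoint and uniformly quasiconvex in a Cayley graph of $K$. The functions $\psi_N(gH)=\phi_N(d(e,gH))$ are finitely supported on $K/H$, and $\psi_N(x^{-1}gH)=\phi_N(d(x,gH))$. Apply Theorems \ref{thm:qc} and \ref{thm:known}(iii).
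\end{proof}

\subsection{Groups acting on trees}

Hyperbolic groups are weakly amenable \cite{O08}, so they have the AP. Theorem \ref{thm:positive} thus follows from Corollary \ref{cor:cutoff} and the next statement.

\begin{prop}\label{prop:tree}
Let $G$ act on a tree $T$. Assume that for every vertex $v$ the stabilizer $G_v$ has the AP, and that $G_v\cap G_u$ admits cut-offs in $G_v$ for every neighbour $u$ of $v$. Then $G$ has the AP.
\end{prop}

\begin{proof}
For vertices $v,w$, let $s_n^{v,w}$ be the indicator function of $\{g: d(v,gw)=n\}$. It belongs to $B_2(G)$ by Theorem \ref{thm:known}(i). The functions $g\mapsto\phi_N(d(v,gv))$ are finite linear combinations of the $s_n^{v,v}$. They are bounded in $B_2(G)$ by Theorem \ref{thm:known}(i) and (iii), and they tend to $1$. So it is enough to show that $s_n^{v,w}\in\I(G)$ for all $n,v,w$. We argue by induction on $n$. For $n=0$ the set in question is empty or is a coset of $G_v$.

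Let $n\geq1$, and let $\Lk(v)$ be the set of neighbours of $v$. For a function $\psi$ on $\Lk(v)$, denote by $\|\psi\|_v$ the Schur multiplier norm of $(x,u)\in G_v\times\Lk(v)\mapsto\psi(x^{-1}u)$. Put
\[ \Psi=\sum_{u\in\Lk(v)}\psi(u)\,s_n^{v,w}s_{n-1}^{u,w}\qquad\text{(pointwise products)}. \]
Thus $\Psi(g)$ vanishes unless $d(v,gw)=n$, and in that case it is the value of $\psi$ at the first step from $v$ towards $gw$. We claim that
\begin{equation}\label{eq:first}
\|\Psi\|_{B_2}\leq\big(\|s_n^{v,w}\|_{B_2}+2\big)\|\psi\|_v .
\end{equation}

Choose a root in $T$. Let $D(x,y)=1$ if $xv$ is the ancestor of $yw$ at distance $n$, and $D(x,y)=0$ otherwise. Then $\|D\|_m\leq1$. If $D(x,y)=1$, the first step from $xv$ towards $yw$ is the ancestor $u(y)$ of $yw$ at distance $n-1$. If $d(xv,yw)=n$ and $D(x,y)=0$, the first step is the parent $(xv)^-$ of $xv$. Put $a(x)=\psi(x^{-1}(xv)^-)$, with $a(x)=0$ if $xv$ is the root. Then
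\[ \Psi(x^{-1}y)=a(x)\big(s_n^{v,w}(x^{-1}y)-D(x,y)\big)+D(x,y)\,\psi(x^{-1}u(y)). \]
In the first term, $|a(x)|\leq\|\psi\|_v$. The second term is block diagonal, with one block for each vertex $x_0v$. The rows of that block are the elements $x_0k$ with $k\in G_v$. Its entries are $\psi(k^{-1}x_0^{-1}u(y))$, where $x_0^{-1}u(y)\in\Lk(v)$. Each block therefore has norm at most $\|\psi\|_v$, and \eqref{eq:first} follows.

If $\psi$ is finitely supported, then $\Psi\in\I(G)$, by the induction hypothesis and because $\I(G)$ is an ideal. By \eqref{eq:first}, the property $\Psi\in\I(G)$ is stable under pointwise limits that are bounded for $\|\cdot\|_v$. Using cut-offs, we get it when $\psi$ is the indicator function of a $G_v$-orbit, hence of a finite union of orbits. These indicator functions satisfy $\|\psi\|_v\leq1$ and tend to $1$. So the property holds for $\psi=1$, and in this case $\Psi=s_n^{v,w}$.
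\end{proof}

\section{Failure of the AP for amalgams of amenable groups}\label{sec:failure}

Theorem \ref{thm:main} will be deduced from a criterion which involves only finite subgroups.

\begin{prop}\label{prop:chain}
Let $G$ be a group with finite subgroups $X_n,V_n,N_n$ $(n\geq0)$ such that
\begin{enumerate}
\item[(a)] $N_n$ contains $X_n$, $V_n$, $X_{n+2}$ and $V_{n+1}$;
\item[(b)] $|V_n|\to\infty$;
\item[(c)] $\sum_n\|e_{X_n}e_{V_n}-e_{N_n}\|_{C^*(N_n)}<\infty$.
\end{enumerate}
Then $G$ does not have the AP.
\end{prop}

The proof is given in \S\ref{sub:proof}, after the construction. The point of the indexing in (a) is that $N_n$ hands the subgroup $V_{n+1}$ to $N_{n+1}$, and the subgroup $X_{n+2}$ to $N_{n+2}$. The even and the odd terms of the sequence $(N_n)$ thus need to share only the groups $V_n$.

\subsection{The example}\label{sub:example}

Let $k$ be an algebraic closure of the field with two elements. Let $k_n$ be its subfield with $q_n=2^{2^n}$ elements, so that $k_{n+1}$ is a quadratic extension of $k_n$. Define additive groups
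\[ V_n=k_{n+2}\times k_{n+2},\qquad H=\bigoplus_{n\geq0}V_n, \]
and fix for each $n$ a group isomorphism $V_{n+1}\simeq k_{n+2}^4$.

Let $i\in\{0,1\}$. In this paragraph and the next, $m$ and $n$ range over the nonnegative integers congruent to $i$ modulo $2$. Let $R_i$ be the commutative unital $k$-algebra with generators $\varepsilon_n,\delta_n$ and relations
\[ \varepsilon_n^2=\varepsilon_n\delta_n=\delta_n^2=0,\qquad \delta_n\varepsilon_m=\delta_n\delta_m=0\quad(m>n). \]
Put $\pi_n=\prod_{m<n}\varepsilon_m$, so that $\pi_i=1$ and $\pi_{n+2}=\pi_n\varepsilon_n$. All the relations are monomials, and none of them divides $\pi_n$ or $\pi_n\delta_n$. These elements are therefore linearly independent. The group $U_i=\bigoplus_nV_n$ acts on the additive group $R_i^4$: the element $(v,w)\in V_n$ acts as multiplication by $1+v\varepsilon_n+w\delta_n$.

Inside $R_i^4$ consider the finite subgroups
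\[ X_n=\pi_n\,k_n^4,\qquad V_{n+1}=\pi_n\delta_n\,k_{n+2}^4, \]
the second being identified with the abstract group $V_{n+1}$ by the isomorphism fixed above. The element $\pi_n\delta_n$ is annihilated by every $\varepsilon_m$ and every $\delta_m$, whether $m<n$, $m=n$ or $m>n$. So $U_i$ fixes $V_{n+1}$ pointwise.

It follows that in each of the two groups
\[ R_0^4\rtimes U_0\qquad\text{and}\qquad(R_1^4\rtimes U_1)\times V_0, \]
the subgroups $V_0,V_1,V_2,\dots$ generate a copy of $H$. Let $G_0$ be the subgroup of the first group generated by $H$ and the $X_n$ with $n$ even. Let $G_1$ be the subgroup of the second generated by $H$ and the $X_n$ with $n$ odd. Each $G_i$ is an extension of one elementary abelian $2$-group by another. Hence it is metabelian and locally finite.

Now let $n\geq0$ be arbitrary, and work in the group $G_i$ with $i\equiv n$ modulo $2$. Put $Z_n=X_{n+2}V_{n+1}$, which is the direct product of its two factors. Since $\pi_{n+2}\varepsilon_n=\pi_{n+2}\delta_n=0$, the group $V_n$ fixes $Z_n$ pointwise. For $u=(v,w)\in V_n$ and $x=\pi_n\xi\in X_n$, we have
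\begin{equation}\label{eq:comm}
[u,x]=uxu^{-1}x^{-1}=\pi_{n+2}\,v\xi+\pi_n\delta_n\,w\xi\in Z_n .
\end{equation}
So $N_n=X_nV_nZ_n$ is a finite group in which $Z_n$ is central, and $e_{N_n}=e_{X_n}e_{V_n}e_{Z_n}$. The commutators \eqref{eq:comm} generate $Z_n$, because $k_n^4$ spans $k_{n+2}^4$ over $k_{n+2}$ and $v,w$ are independent.

\begin{lemma}\label{lem:angle}
$\|e_{X_n}e_{V_n}-e_{N_n}\|_{C^*(N_n)}\leq q_n^{-1/2}$.
\end{lemma}

\begin{proof}
We compute in an irreducible unitary representation of $N_n$. There $Z_n$ acts by a character $\chi$. If $\chi$ is trivial, then $e_{X_n}e_{V_n}=e_{N_n}$. Assume that $\chi$ is not trivial, so that $e_{N_n}=0$. For $x\in X_n$ and $u\in V_n$,
\[ e_{V_n}\,x\,e_{V_n}=e_{V_n}\,uxu^{-1}\,e_{V_n}=\chi([u,x])\,e_{V_n}\,x\,e_{V_n}. \]
Hence $e_{V_n}xe_{V_n}=0$ unless $x$ belongs to
\[ X'=\{x\in X_n:\chi([u,x])=1\text{ for all }u\in V_n\}. \]
By \eqref{eq:comm}, $X'$ is a $k_n$-linear subspace of $X_n$, since a scalar in $k_n$ can be absorbed into $v$ and $w$. It is a proper subspace, since the commutators generate $Z_n$. Therefore
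\[ \|e_{X_n}e_{V_n}\|^2=\|e_{V_n}e_{X_n}e_{V_n}\|\leq|X'|/|X_n|\leq1/q_n.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The groups $G_0$ and $G_1$ embed in $G=G_0*_HG_1$, and their two copies of each $V_n$ coincide there. The subgroups $X_n,V_n,N_n$ satisfy (a) and (b) by construction, and (c) by Lemma \ref{lem:angle}. So $G$ does not have the AP. As $X_n$ and $V_n$ generate $N_n$, which contains $X_{n+2}$ and $V_{n+1}$, the finite set $X_0\cup X_1\cup V_0$ generates $G$.
\end{proof}

\subsection{Proof of the criterion}\label{sub:proof}

We need two elementary lemmas. The first is the obstruction used in \cite{LdlS11,HdL13}.

\begin{lemma}\label{lem:cauchy}
Let $\mu_n$ be finitely supported probability measures on a group $G$ such that $\|\mu_n\|_\infty\to0$ and $\sum_n\|\mu_n-\mu_{n+1}\|_Q<\infty$. Then $G$ does not have the AP.
\end{lemma}

\begin{proof}
The sequence converges in $Q(G)$. Its limit is a weak* continuous functional on $B_2(G)$. This functional vanishes on the finitely supported functions, hence on $\I(G)$, and it takes the value $1$ at the constant function $1$.
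\end{proof}

\begin{lemma}\label{lem:finite}
Let $N$ be a finite subgroup of $G$, let $\nu$ be a function supported on $N$, and let $\alpha,\beta$ be finitely supported probability measures on $G$. Then $\|\alpha\nu\beta\|_Q\leq\|\nu\|_{C^*(N)}$.
\end{lemma}

\begin{proof}
By convexity and translation invariance, we may assume that $\alpha=\beta=\delta_e$. The matrix $(\nu(x^{-1}y))_{x,y\in N}$ has operator norm $\|\nu\|_{C^*(N)}$. Its entrywise product with $(\varphi(x^{-1}y))_{x,y\in N}$ has norm at most $\|\nu\|_{C^*(N)}\|\varphi\|_{B_2}$. The coefficient of this product at the constant unit vector of $\ell^2(N)$ is $\langle\nu,\varphi\rangle$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:chain}]
Denote by $\eta_n$ the $n$-th term of the series in (c). Define probability measures
\[ \nu_n=\begin{cases}e_{X_n}\,e_{V_n}\,e_{X_{n+1}}&\text{if $n$ is even,}\\ e_{X_{n+1}}\,e_{V_n}\,e_{X_n}&\text{if $n$ is odd.}\end{cases} \]
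If $n$ is even, (a) gives $e_{N_n}\nu_{n+1}=e_{N_n}e_{X_{n+2}}e_{V_{n+1}}e_{X_{n+1}}=e_{N_n}e_{X_{n+1}}$. Hence
\begin{equation}\label{eq:even}
\nu_n-e_{N_n}\nu_{n+1}=(e_{X_n}e_{V_n}-e_{N_n})\,e_{X_{n+1}} .
\end{equation}
If $n$ is odd, (a) gives $\nu_{n+1}e_{N_n}=e_{X_{n+1}}e_{V_{n+1}}e_{X_{n+2}}e_{N_n}=e_{X_{n+1}}e_{N_n}$. Hence
\begin{equation}\label{eq:odd}
\nu_n-\nu_{n+1}e_{N_n}=e_{X_{n+1}}\,(e_{V_n}e_{X_n}-e_{N_n}).
\end{equation}
The two expressions in parentheses are adjoint to each other, so both have norm $\eta_n$ in $C^*(N_n)$.

Put $\alpha_0=\beta_0=\delta_e$, and
\[ (\alpha_{n+1},\beta_{n+1})=\begin{cases}(\alpha_ne_{N_n},\ \beta_n)&\text{if $n$ is even,}\\ (\alpha_n,\ e_{N_n}\beta_n)&\text{if $n$ is odd.}\end{cases} \]
Let $\mu_n=\alpha_n\nu_n\beta_n$. Then $\mu_n-\mu_{n+1}$ is obtained from \eqref{eq:even} or \eqref{eq:odd} by multiplying by $\alpha_n$ on the left and by $\beta_n$ on the right. Lemma \ref{lem:finite} gives $\|\mu_n-\mu_{n+1}\|_Q\leq\eta_n$. Convolution by a probability measure does not increase the supremum norm, so $\|\mu_n\|_\infty\leq\|e_{V_n}\|_\infty=1/|V_n|\to0$. We conclude by Lemma \ref{lem:cauchy}.
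\end{proof}

\begin{rem}
In the example, every $\mu_n$ is supported on $G_0G_1$. If $v_i$ is the vertex of the Bass--Serre tree with stabilizer $G_i$, the indicator function of $G_0G_1$ is $s_1^{v_0,v_1}$. So this function does not belong to $\I(G)$, and the induction in Proposition \ref{prop:tree} breaks down at its very first step.
\end{rem}

\section{The case of free groups}\label{sec:free}

Free groups have no finite subgroups to average over, and we use quasirandom matrices instead. Let $W_n=\{0,1\}^n$ be the set of binary words of length $n$. We identify a subset of $W_n\times W_n$ with its indicator matrix. A \emph{lift} of a pair $(c,y)\in W_n\times W_n$ is one of the four pairs $(ci,yj)\in W_{n+1}\times W_{n+1}$ with $i,j\in\{0,1\}$.

\begin{lemma}\label{lem:random}
There are partitions $W_n\times W_n=I_n\sqcup O_n$, with $I_0=\emptyset$, and a constant $A$ such that:
\begin{enumerate}
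\item[(i)] $I_{n+1}$ consists of exactly one lift of each element of $O_n$;
\item[(ii)] $|O_n|\geq\frac34\,4^n$;
\item[(iii)] for $n\geq1$, the matrix $T_n=\frac{1}{|I_n|}1_{I_n}-\frac1{|O_n|}1_{O_n}$ has operator norm at most $A\,2^{-3n/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho_n=|O_n|/4^n$. Whatever lifts are chosen, $\rho_0=1$ and $\rho_{n+1}=1-\rho_n/4$. This gives (ii), and also $|I_n|\geq\frac3{16}4^n$ for $n\geq1$. Let $J_n$ be the matrix on $W_n\times W_n$ with all entries equal to $1$, and put $M_n=1_{O_n}-\rho_nJ_n$.

Given $O_n$, choose the lifts independently and uniformly at random. Then
\[ 1_{I_{n+1}}=\tfrac14\,1_{O_n}\otimes J_1+\Xi , \]
where each of the four $2^n\times2^n$ blocks of $\Xi$, obtained by fixing $(i,j)$, has independent centred entries bounded by $1$. The expected norm of such a block is $O(2^{n/2})$; see \cite[Theorem 4.4.5]{V18}. So the lifts can be chosen with $\|\Xi\|\leq A'2^{n/2}$, for an absolute constant $A'$. Now
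\[ M_{n+1}=-\big(1_{I_{n+1}}-\tfrac{\rho_n}4J_{n+1}\big)=-\tfrac14M_n\otimes J_1-\Xi, \]
and $\|J_1\|=2$. Thus $\|M_{n+1}\|\leq\frac12\|M_n\|+A'2^{n/2}$, and $\|M_n\|=O(2^{n/2})$ by induction. Finally $T_n=-(|I_n|^{-1}+|O_n|^{-1})M_n$, which gives (iii).
\end{proof}

We now define the amalgam by a graph with two labellings, in the manner of Stallings \cite{St83}. Take two copies $F_0,F_1$ of $\mathbb F_2$, and choose an infinite free family in each of them. Identify the binary words of even length with distinct members of the family in $F_0$, and the words of odd length with distinct members of the family in $F_1$. Leave infinitely many members of each family unused.

Let $Y$ be the following graph, with multiple edges. Its vertices are the binary words. For each $(c,y)\in O_n$, with lift $(c',y')\in I_{n+1}$, there is an edge joining $y$ and $y'$. This edge carries the two labels $c$ and $c'$, one of which lies in $F_0$ and the other in $F_1$. Let $E_n$ be the set of these edges. It is in bijection both with $O_n$ and with $I_{n+1}$. To make $Y$ connected, join each nonempty word to its longest proper prefix by one more edge, labelled by a new member of each family. Orient every edge from its endpoint of odd length to its endpoint of even length.

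\begin{lemma}\label{lem:immersion}
Distinct edges at a vertex of $Y$ have distinct labels in $F_0$ and distinct labels in $F_1$.
\end{lemma}

\begin{proof}
The additional edges have labels used nowhere else. Consider an edge of $E_{n-1}\cup E_n$ at the vertex $z\in W_n$, and one of its labels $c$. We show that $z$ and $c$ determine the edge. If $c$ has length $n$, the edge is the one attached to $(c,z)\in I_n\sqcup O_n$. If $c$ has length $n+1$, it is the edge of $E_n$ attached to $(\bar c,z)\in O_n$, where the bar deletes the last letter. If $c$ has length $n-1$, it is the edge of $E_{n-1}$ attached to $(c,\bar z)\in O_{n-1}$.
\end{proof}

Reading the labels along a path $\gamma$ gives elements $\alpha(\gamma)\in F_0$ and $\beta(\gamma)\in F_1$, a label being inverted when its edge is crossed backwards. By Lemma \ref{lem:immersion}, a reduced path gives reduced words in the free families. So $\alpha$ and $\beta$ are injective homomorphisms on the fundamental group $H=\pi_1(Y)$. We let
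\[ G=F_0*_HF_1 \]
be the corresponding amalgam.

\begin{proof}[Proof of Theorem \ref{thm:free}]
For each vertex $y$ choose a path $\gamma_y$ from the base point to $y$, and put $t_y=\alpha(\gamma_y)^{-1}\beta(\gamma_y)\in G$. Let $e$ be an edge from $y$ to $z$, with labels $a\in F_0$ and $b\in F_1$. The loop $\gamma_y\,e\,\gamma_z^{-1}$ gives the relation $\alpha(\gamma_y)\,a\,\alpha(\gamma_z)^{-1}=\beta(\gamma_y)\,b\,\beta(\gamma_z)^{-1}$ in $G$, that is,
\[ a\,t_z=t_y\,b . \]
Call this element $g_e$. For $(c,z)\in W_n\times W_n$, the edge attached to $(c,z)$ belongs to $E_{n-1}$ if $(c,z)\in I_n$, and to $E_n$ if $(c,z)\in O_n$. In both cases its element is
\[ g(c,z)=\begin{cases}c\,t_z&\text{if $n$ is even,}\\ t_z\,c&\text{if $n$ is odd.}\end{cases} \]

Let $\mu_n$ be the image under $e\mapsto g_e$ of the uniform probability measure on $E_n$. For fixed $z$ the map $c\mapsto g(c,z)$ is injective, so $\|\mu_n\|_\infty\leq2^n/|O_n|\to0$. For every function $\varphi$ on $G$ and every $n\geq1$,
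\[ \langle\mu_{n-1}-\mu_n,\varphi\rangle=\sum_{c,z\in W_n}T_n(c,z)\,\varphi(g(c,z)). \]

For $1<p\leq\infty$, let $\|\varphi\|_{(p)}$ be the completely bounded norm of the Schur multiplier $(\varphi(x^{-1}y))$ on $S^p$. Thus $\|\varphi\|_{(\infty)}=\|\varphi\|_{B_2}$. Up to transposition, the matrix $(\varphi(g(c,z)))$ is obtained from $(\varphi(x^{-1}y))$ by selecting and possibly repeating rows and columns. It is therefore a multiplier of $S^p$ with norm at most $\|\varphi\|_{(p)}$. The sum of the entries of a $2^n\times2^n$ matrix is at most $2^n$ times its $S^p$-norm in absolute value, and $\|T_n\|_{S^p}\leq2^{n/p}\|T_n\|$. By Lemma \ref{lem:random},
\begin{equation}\label{eq:Sp}
|\langle\mu_{n-1}-\mu_n,\varphi\rangle|\leq A\,2^{-n(1/2-1/p)}\|\varphi\|_{(p)} .
\end{equation}
With $p=\infty$, Lemma \ref{lem:cauchy} shows that $G$ does not have the AP.

Now let $1<p<\infty$ with $p\neq2$, and suppose that $L^p(\mathcal L(G))$ has the OAP. By \cite[Section 3]{LdlS11}, there is then a net $(\varphi_\iota)$ in the Fourier algebra $A(G)\subset c_0(G)$ which tends to $1$ pointwise and satisfies $S=\sup_\iota\|\varphi_\iota\|_{(p)}<\infty$. Conjugate exponents give the same norm, so we may assume that $p>2$. As $\varphi_\iota\in c_0(G)$ and $\|\mu_n\|_\infty\to0$, we have $\lim_n\langle\mu_n,\varphi_\iota\rangle=0$. Summing \eqref{eq:Sp}, we get
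\[ |\langle\mu_m,\varphi_\iota\rangle|\leq AS\sum_{n>m}2^{-n(1/2-1/p)} . \]
For fixed $m$ the left side tends to $1$ along the net. The right side is less than $1$ for large $m$, a contradiction.
\end{proof}

\section{Operator algebras and variants}\label{sec:oa}

The reduced $C^*$-algebra of $G_0*_HG_1$ is the reduced amalgamated free product of $C^*_r(G_0)$ and $C^*_r(G_1)$ over $C^*_r(H)$, with respect to the canonical conditional expectations. The same holds for the von Neumann algebras. Dykema and Smith \cite{DS} raised the question of how such products behave with respect to completely bounded approximation. By \cite[Theorem 2.1]{HK94}, Theorem \ref{thm:main} shows that they can destroy even the weakest of these properties, although they preserve exactness.

\begin{corollary}
There is a reduced amalgamated free product of two unital AF algebras over a commutative subalgebra which does not have the OAP. There is a tracial amalgamated free product of two hyperfinite von Neumann algebras over an abelian subalgebra which does not have the weak* OAP.
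\end{corollary}

The group $G$ of Theorem \ref{thm:main} is exact by \cite{D04}. A subgroup of $G$ with property (T) is finitely generated and fixes a vertex of the Bass--Serre tree \cite{Wat82}, so it is finite. This justifies the comment made after the theorem.

The proof of Theorem \ref{thm:main} applies to every group containing copies of $G_0$ and $G_1$ that agree on $H$. This gives two variants.

\begin{corollary}
\begin{enumerate}
\item[(i)] There is an HNN extension of a metabelian group, along abelian subgroups, which does not have the AP.
\item[(ii)] There is an amalgam of two finitely generated solvable groups, over a finitely generated subgroup, which does not have the AP.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), take the HNN extension of $G_0\times G_1$ with the relations $t(h,e)t^{-1}=(e,h)$ for $h\in H$. Its subgroups $tG_0t^{-1}$ and $G_1$ agree on $H$.

For (ii), let $W(K)=(K\,\mathrm{Wr}\,\Z)\,\mathrm{Wr}\,\Z$ be the iterated unrestricted wreath product. Embed $K$ in it as the constant functions in the copy of $K\,\mathrm{Wr}\,\Z$ lying over $0$. This embedding is compatible with passing to subgroups. If $K$ is countable, it is contained in a finitely generated subgroup of $W(K)$, by the argument of Neumann and Neumann \cite{NN59}. Indeed, each element of $K$ is a commutator in $D=K\,\mathrm{Wr}\,\Z$. If $d_1,d_2,\dots$ lists the entries of these commutators, let $F\in D^{\Z}$ take the value $d_j$ at $2^j$ and be trivial elsewhere. For $j\neq l$, the commutator of the translates of $F$ that move $2^j$ and $2^l$ to $0$ is supported at $0$, with value $[d_j,d_l]$. So $F$ and the shift generate a group containing $K$.

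Choose a finitely generated $H'\subset W(H)$ containing $H$, and finitely generated groups $G_i'\subset W(G_i)$ containing $G_i$ and $H'$. The groups $G_i'$ are solvable, and $G_0'*_{H'}G_1'$ contains copies of $G_0$ and $G_1$ that agree on $H$.
\end{proof}

By Theorem \ref{thm:positive}, the subgroup $H$ in Theorem \ref{thm:free} cannot be finitely generated. We do not know whether the AP is preserved by amalgamation over cyclic subgroups, or whether there is a counterexample with finitely presented amenable factors.

\end{document}
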